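\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\H{\mathcal{H}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\T{\mathcal{T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{Maximal and reduced Roe algebras of spaces without expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
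\v{S}pakula and Willett proved that the quotient map from the maximal to the reduced Roe algebra of a bounded geometry metric space $X$ is an isomorphism on $K$-theory if $X$ coarsely embeds in Hilbert space. We prove this whenever $X$ contains no expander; for a bounded degree graph, this means that the separation profile is sublinear. We also prove the coarse Baum--Connes conjecture for all such spaces. The hypothesis is optimal in the following sense: a space that contains an expander receives an injective bornologous map from a space for which both conclusions fail. The proofs use a Dirac--dual-Dirac argument in which the coarse embedding is replaced by a field of Euclidean metrics, obtained by convex duality.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countable group. The quotient map from its maximal to its reduced $C^*$-algebra is injective exactly when $\Gamma$ is amenable \cite{Hul}. It is invertible on $K$-theory under the much weaker assumption that $\Gamma$ is a-T-menable \cite{HK}.

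In coarse geometry the corresponding map is the quotient
\[
\lambda:C^*_{max}(X)\to C^*(X)
\]
from the maximal Roe algebra of Gong, Wang and Yu \cite{GWY} to the usual Roe algebra. Here and throughout, all metric spaces denoted $X$ or $Y$ are uniformly discrete and have bounded geometry. \v{S}pakula and Willett proved the following.

\begin{theorem}[{\cite[Proposition 1.3 and Theorem 1.4]{SW}}]\label{sw}
If $X$ has property A, then $\lambda$ is an isomorphism. If $X$ coarsely embeds in Hilbert space, then $\lambda$ induces an isomorphism on $K$-theory. Both statements also hold for uniform Roe algebras.\qed
\end{theorem}

The converse of the first statement was recently established in \cite{DT} and \cite{FLZ}. The second statement was extended to spaces with an `A-by-CE' coarse fibration by Guo, Luo, Wang and Zhang \cite{GLWZ}. For the Roe algebra, it was extended to spaces that coarsely embed in some $\ell^p$, $1\le p<\infty$, by Guo, Li and Wang \cite[Corollary 1.4]{GLW}. On the other hand, it fails for expanders of large girth \cite{WY1,WY2}.

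Our main result is that expanders are the only obstruction. We say that $X$ \emph{contains an expander} if a sequence of expander graphs maps into $X$ by injective, uniformly Lipschitz maps (Definition \ref{expdef}).

\begin{theorem}\label{main}
If $X$ contains no expander, then $\lambda_*:K_*(C^*_{max}(X))\to K_*(C^*(X))$ is an isomorphism.
\end{theorem}

The same construction computes both groups.

\begin{theorem}\label{cbc}
If $X$ contains no expander, then the coarse assembly map
\[
\mu:\lim_{r\to\infty}K_*(P_r(X))\to K_*(C^*(X))
\]
and its maximal version $\mu_{max}$ are isomorphisms.
\end{theorem}

This extends the results of Yu for Hilbert space \cite{Yu}, of Wang, Xie, Yu and Zhu for $\ell^p$ \cite{WXYZ}, and of Deng, Wang and Yu for certain relative expanders \cite{DWY}. The counterexamples to surjectivity \cite{HLS} and to injectivity \cite{OAI} of $\mu$ are built from expanders, and Theorem \ref{cbc} shows that this is unavoidable. By descent \cite{Roe}, it also gives the Novikov conjecture for groups that have a finite classifying space and contain no expander.

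Among hypotheses that pass to subgraphs, ours is the weakest possible. Recall that a map is \emph{bornologous} if for every $R$ it sends sets of diameter at most $R$ to sets of uniformly bounded diameter.

\begin{theorem}\label{sharp}
The following are equivalent.
\begin{enumerate}
\item $X$ contains no expander.
\item For every $Y$ admitting an injective bornologous map to $X$, the map $\lambda:C^*_{max}(Y)\to C^*(Y)$ induces an isomorphism on $K$-theory.
\item Every such $Y$ satisfies the coarse Baum--Connes conjecture.
\end{enumerate}
\end{theorem}

The paper is organised as follows. Section \ref{defsec} fixes notation and Section \ref{exsec} gives examples. Section \ref{formsec} contains the main new idea. For a finite set $F\subseteq X$, we attach to each point $\xi$ of $\C^F$ a Euclidean metric on $\C^F$. In this metric the basis vectors $\delta_x$ vary slowly with $x$, and those close to $\xi$ are indexed by a set of bounded diameter. No single metric need work for all $\xi$. In Section \ref{bottsec} we build Bott projections from these metrics. Sections \ref{mainsec}, \ref{cbcsec} and \ref{sharpsec} prove Theorems \ref{main}, \ref{cbc} and \ref{sharp} respectively.

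\begin{remark}
Several ingredients are borrowed. Bott elements defined by nonlinear maps into Hilbert space come from Kasparov and Yu \cite{KY}, and were combined with a Dirac operator in \cite{WXYZ}. The reduction to finite pieces, with a separate Dirac map for each piece, follows the pattern of \cite[Chapter 12]{WY}. The direct sum trick in Proposition \ref{bott} is standard. Lemma \ref{cut} is a weighted form of the known relation between separators and expanding subgraphs \cite{Hume}, and convex duality was used to relate embeddings to Poincar\'e inequalities in \cite{Tes}.
\end{remark}

\begin{remark}\label{uniform}
We do not extend the part of Theorem \ref{sw} that concerns \emph{uniform} Roe algebras. Our argument uses matrices whose size depends on the finite piece $F$, and the uniform Roe algebra would require a bound on their ranks.
\end{remark}

\subsection{Definitions and notation}\label{defsec}

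Let $N_R$ be the largest cardinality of a closed ball of radius $R$ in $X$. For a finite set $F\subseteq X$, let $G_R(F)$ be the graph on $F$ in which distinct points are adjacent if their distance is at most $R$. For a set $A$ of vertices of a graph, $\partial A$ is the set of edges with exactly one end in $A$.

\begin{definition}\label{expdef}
A finite graph is an \emph{$h$-expander} if $|\partial A|\ge h|A|$ for every set $A$ containing at most half of the vertices. The space $X$ \emph{contains an expander} if there are $R,h>0$ such that $G_R(F)$ is an $h$-expander for arbitrarily large finite sets $F\subseteq X$.
\end{definition}

A family $(g_x)$ in a normed space, indexed by a subset of $X$, has \emph{$(R,\epsilon)$-variation} if $\|g_x-g_y\|\le\epsilon$ whenever $d(x,y)\le R$.

Fix a separable infinite dimensional Hilbert space $\H$. An $X$-by-$X$ matrix $T$ has \emph{propagation at most $R$} if $T(x,y)=0$ whenever $d(x,y)>R$. Let $\C[X]$ be the $*$-algebra of finite propagation matrices with uniformly bounded entries in $\K(\H)$. The Roe algebra $C^*(X)$ is its closure in $\mathcal{B}(\ell^2(X,\H))$, and $C^*_{max}(X)$ is its enveloping $C^*$-algebra. We need the following form of \cite[Lemma 1.10]{SW}.

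\begin{lemma}\label{fund}
A matrix $T$ of propagation at most $R$ with uniformly bounded entries in $\mathcal{B}(\H)$ defines a multiplier of $C^*_{max}(X)$ of norm at most $2N_R\sup_{x,y}\|T(x,y)\|$.
\end{lemma}

\begin{proof}
Colouring the entries greedily splits $T$ into at most $2N_R$ matrices, each with at most one non-zero entry in every row and column. If $T$ is of this form and its entries are contractions, then $1-T^*T=T_0^*T_0$ for a diagonal matrix $T_0$. Hence $(TT')^*(TT')\le T'^*T'$ in $C^*_{max}(X)$ for all $T'\in\C[X]$.
\end{proof}

\subsection{Examples and questions}\label{exsec}

\begin{example}
A connected graph of bounded degree contains no expander if and only if its separation profile, in the sense of \cite{BST}, is sublinear \cite{Hume}. Any space without weakly embedded expanders in Gromov's sense contains no expander.
\end{example}

\begin{example}
A space that coarsely embeds in $L^p$, $1\le p<\infty$, contains no expander, by Matou\v{s}ek's inequality \cite{Mat}. The same holds for every Banach space with the property (H) of \cite{KY}, including separable Banach lattices of finite cotype. This follows from the proof of the main theorem of \cite{BGL}: that proof uses the lower control on the embedded expanders only to show that their average displacement tends to infinity, which here follows from bounded geometry. For property (H), injectivity of $\mu$ was proved in \cite{CWY15}.
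\end{example}

\begin{example}
The relative expanders of Arzhantseva and Tessera \cite{AT} contain no expander, but coarsely embed in no $L^p$. More generally, suppose that $X$ has a bornologous map to a space that coarsely embeds in Hilbert space, and that the preimages of balls of each fixed radius do so uniformly. The Poincar\'e inequality would place all but a small proportion of an expander in one such preimage. The last step in the proof of Lemma \ref{girth} would then produce expanders inside these preimages, which is impossible. This covers the spaces in \cite{GLWZ}.
\end{example}

\begin{example}
One cannot restrict to $Y=X$ in Theorem \ref{sharp}. For any $X$, an Eilenberg swindle shows that both Roe algebras of $X\times\N$ have zero $K$-theory.
\end{example}

For some spaces one can restrict to $Y=X$. The following is proved in Section \ref{sharpsec}.

\begin{corollary}\label{box}
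Let $X$ be a coarse disjoint union of finite spaces that admits a fibred coarse embedding in Hilbert space, for instance a box space of an a-T-menable group. Then $\lambda_*$ is an isomorphism if and only if $X$ contains no expander.
\end{corollary}

In particular, the two $K$-theoretic questions in \cite[Example 1.15]{SW} reduce to whether the box space considered there contains an expander. The main problem that we leave open is the following.

\begin{question}
If $X$ contains no expander, does $\lambda:C^*_{u,max}(X)\to C^*_u(X)$ induce an isomorphism on $K$-theory?
\end{question}

\section{Cuts and quadratic forms}\label{formsec}

\emph{From here until the end of Section \ref{cbcsec}, we assume that $X$ contains no expander.} We first show that every probability measure with small atoms has a balanced cut that is cheap for any given weighting of the edges.

\begin{lemma}\label{cut}
For all $R,\delta>0$ there is $\theta>0$ with the following property. Let $F\subseteq X$ be finite, let $\nu$ be a probability measure on $F$ with $\nu(x)\le\theta$ for all $x$, and let $w$ be a measure of mass at most one on the edges of $G_R(F)$. Then there is $A\subseteq F$ with $\frac14\le\nu(A)\le\frac12$ and $w(\partial A)\le\delta$.
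\end{lemma}

\begin{proof}
Put $K=4N_R/\delta$ and $h=\delta e^{-K}/4$. Choose $N\ge1$ such that $G_R(V)$ is not an $h$-expander when $|V|>N$, and put $\theta=1/(2N)$. Let $m(x)$ be the total weight of the edges at $x$, so that $m(F)\le2$.

For $s\in[0,K)$, partition $F$ into the singletons on which $m$ vanishes and the sets
\[
\{x\mid jK\le s+\log m(x)<(j+1)K\},\qquad j\in\Z.
\]
An edge $xy$ with $0<m(x)\le m(y)$ joins different parts for at most a proportion $K^{-1}\log(m(y)/m(x))$ of the values of $s$. Moreover,
\[
w(xy)\log\frac{m(y)}{m(x)}\le m(x)\,\frac{m(y)}{m(x)}=m(y).
\]
Summing over the edges, we find an $s$ for which the edges between different parts have weight at most $N_R\,m(F)/K\le\delta/2$.

Suppose that some part $V$ has $\nu(V)>\frac12$. Then $|V|>N$, so $V$ splits into non-empty sets $V'$ and $V''$ joined by fewer than $h\min(|V'|,|V''|)$ edges. Label them so that $\nu(V')\le\frac12$. As $m$ varies by a factor of at most $e^K$ on $V$, these edges have weight at most
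\[
h|V'|\max_V m\le he^K m(V').
\]
Replace $V$ by $V'$ and $V''$, and repeat with $V''$ for as long as its measure exceeds $\frac12$. The sets $V'$ that arise are disjoint, so the newly cut edges have total weight at most $2he^K=\delta/2$.

Now every part has measure at most $\frac12$, and the edges between parts have weight at most $\delta$. If some part has measure at least $\frac14$, let $A$ be that part. Otherwise, form $A$ by adding parts until their total measure first reaches $\frac14$.
\end{proof}

For a Hermitian form $Q$ we write $Q(v)$ for $Q(v,v)$. The standard norm on $\C^F$ is denoted $|\cdot|$.

\begin{proposition}\label{forms}
For all $R,\epsilon>0$ there is $S>0$ with the following property. For each non-empty finite $F\subseteq X$ there is a continuous family $(Q_\xi)_{\xi\in\C^F}$ of Hermitian forms on $\C^F$ such that, for all $\xi$:
\begin{enumerate}
\item $Q_\xi(v)\ge\epsilon^2|v|^2/4$ for all $v$;
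\item $Q_\xi(\delta_x-\delta_y)\le\epsilon^2$ whenever $d(x,y)\le R$;
\item the set $\{x\in F\mid Q_\xi(\xi-\delta_x)<1\}$ has diameter at most $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a positive semidefinite form $Q$ \emph{admissible} if $Q(\delta_x-\delta_y)\le\epsilon^2/2$ whenever $d(x,y)\le R$. The admissible forms constitute a convex set. Take $\theta$ from Lemma \ref{cut} with $\delta=\epsilon^2/32$, and put
\[
S=4R\big(\sqrt{3/\theta}+2\big)/\epsilon.
\]

Suppose first that $\nu$ is a probability measure on $F$ whose atoms are at most $\theta$. By Lemma \ref{cut} and the minimax theorem, there is a random set $A$, always satisfying $\frac14\le\nu(A)\le\frac12$, such that each edge lies in $\partial A$ with probability at most $\delta$. The form
\[
Q(v)=16\,\mathbb{E}\,\Big|\sum_{x\in A}v(x)\Big|^2
\]
is then admissible. For any $c\in\C$ we have $\sum_x\nu(x)|c-\chi_A(x)|^2\ge\nu(A)(1-\nu(A))\ge\frac3{16}$. Hence, for every $\xi$,
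\begin{equation}\label{spread}
\sum_{x\in F}\nu(x)\,Q(\xi-\delta_x)\ge3.
\end{equation}

Now fix $\xi$. We claim that there are an admissible $Q$ and a possibly empty set $Z\subseteq F$ of diameter at most $S$ such that
\begin{equation}\label{far}
Q(\xi-\delta_x)>2\quad\text{for all }x\in F\setminus Z.
\end{equation}

\emph{Case 1: for some $z\in F$, every admissible $Q$ satisfies $Q(\xi-\delta_z)\le3/\theta$.} Put $g(x)=\epsilon\, d(x,z)/(2R)$ and $Q(v)=|\sum_xg(x)v(x)|^2$. This form is admissible and $g(z)=0$, so $c=\sum_xg(x)\xi(x)$ satisfies $|c|\le\sqrt{3/\theta}$. As $Q(\xi-\delta_x)=|c-g(x)|^2$, we may take $Z=\{x\mid g(x)<\sqrt{3/\theta}+2\}$.

\emph{Case 2: for each $z\in F$ there is an admissible $Q_z$ with $Q_z(\xi-\delta_z)>3/\theta$.} Then for \emph{every} probability measure $\nu$ on $F$, some admissible form satisfies (\ref{spread}) at $\xi$. Indeed, we use $Q_z$ if $\nu(z)>\theta$ for some $z$, and the form constructed above otherwise. It follows that the convex set
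\[
\{(Q(\xi-\delta_x))_{x\in F}\mid Q\text{ admissible}\}\subseteq\R^F
\]
meets the open orthant $(2,\infty)^F$: a separating functional would be a multiple of a probability measure violating (\ref{spread}) for all admissible $Q$. So (\ref{far}) holds with $Z$ empty, and the claim is proved.

For fixed $Q$ and $Z$, condition (\ref{far}) is open in $\xi$. There is therefore a locally finite partition of unity $(\phi_i)$ on $\C^F$, with pairs $(Q_i,Z_i)$ as in the claim that satisfy (\ref{far}) wherever $\phi_i\ne0$. Define
\[
Q_\xi(v)=\frac{\epsilon^2}{4}|v|^2+\sum_i\phi_i(\xi)Q_i(v).
\]
Properties (1) and (2) are immediate. If $Q_\xi(\xi-\delta_x)<1$, then the sum of the $\phi_i(\xi)$ over those $i$ with $x\in Z_i$ exceeds $\frac12$. Any two such points $x$ thus lie in a common $Z_i$, which gives (3).
\end{proof}

\section{The Bott and Dirac maps}\label{bottsec}

Let $\Sigma_F$ be the one-point compactification of $\C^F$. A projection $b\in M_k(C(\Sigma_F))$ is a \emph{Bott projection} if $[b]-[b(\infty)]$ generates $K_0(C_0(\C^F))\cong\Z$. The next proposition says that a slowly varying family of unitaries conjugates a fixed Bott projection to projections with well separated supports.

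\begin{proposition}\label{bott}
For all $R,\epsilon>0$ there is $S>0$ with the following property. For each non-empty finite $F\subseteq X$ there are $k\in\N$, a Bott projection $b\in M_k(C(\Sigma_F))$, and unitaries $(u_x)_{x\in F}$ in $M_k(C(\Sigma_F))$ of $(R,\epsilon)$-variation, such that the following holds. If
\[
q=b(\infty),\qquad f_x=u_x^*bu_x-q,\qquad U_x=\{\xi\in\Sigma_F\mid f_x(\xi)\ne0\},
\]
then $U_x\cap U_y=\emptyset$ whenever $d(x,y)>S$.
\end{proposition}

\begin{proof}
We may assume that $\epsilon<1$. Let $\gamma$ be an irreducible Clifford representation of the Euclidean space $\C^F\oplus\R$. Thus $\gamma$ is real linear, takes values in self-adjoint matrices, and satisfies $\gamma(v)^2=|v|^2$. Define a $\pi$-Lipschitz map $\sigma$ from $\C^F$ to the unit sphere of $\C^F\oplus\R$ by
\[
\sigma(v)=\Big(\frac{\sin\pi|v|}{|v|}\,v,\ \cos\pi|v|\Big)\ \text{ if }|v|\le1,\qquad \sigma(v)=(0,-1)\ \text{ if }|v|\ge1.
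\]
Then $\beta=\frac12(1+\gamma\circ\sigma)$ is the standard Bott projection \cite{ABS}. It is $2$-Lipschitz, whatever the dimension, and $\beta(v)$ equals a constant $q_0$ for $|v|\ge1$.

Apply Proposition \ref{forms} with $R$ and $\epsilon'=\epsilon/12$ to obtain $S$ and $(Q_\xi)$. Let $A_\xi$ be the positive matrix with $|A_\xi v|^2=Q_\xi(v)$. For $x\in F$ and $t\in[0,1]$, put
\[
p_{x,t}(\xi)=\beta\big(A_\xi(\xi-t\delta_x)\big).
\]
As $A_\xi\ge\epsilon'/2$, all these functions equal $q_0$ outside one compact set. So $t\mapsto p_{x,t}$ is a norm continuous path of projections over $\Sigma_F$. These paths have three properties.
\begin{itemize}
\item For each $t$, the family $(p_{x,t})_{x\in F}$ has $(R,2\epsilon')$-variation.
\item The projection $b_0=p_{x,0}$ does not depend on $x$. It is a Bott projection, since the straight line from $A_\xi$ to $1$ gives a homotopy from $b_0$ to $\beta$.
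\item If $p_{x,1}(\xi)\ne q_0$, then $Q_\xi(\xi-\delta_x)<1$.
\end{itemize}

The lengths of the paths are not controlled, so we trade length for matrix size. Choose $0=t_0<\dots<t_m=1$ such that the projections $p_x^i=p_{x,t_i}$ satisfy $\|p^i_x-p^{i+1}_x\|\le\epsilon'$ for all $x$ and $i$. The projections
\begin{align*}
P_x&=p_x^0\oplus(1-p_x^1)\oplus p_x^1\oplus\dots\oplus(1-p_x^m)\oplus p_x^m,\\
P'_x&=p_x^0\oplus(1-p_x^0)\oplus p_x^1\oplus\dots\oplus(1-p_x^{m-1})\oplus p_x^m
\end{align*}
differ by at most $\epsilon'$. Hence there is a unitary $z_x$ with $z_x^*P_xz_x=P_x'$ and $\|z_x-1\|\le2\epsilon'$.

For a projection $p$, the self-adjoint unitary $s(p)=\left(\begin{smallmatrix}p&1-p\\1-p&p\end{smallmatrix}\right)$ conjugates $1\oplus0$ to $p\oplus(1-p)$, and $\|s(p)-s(p')\|=2\|p-p'\|$. Put $E=(1\oplus0)^{\oplus m}$ and
\[
v_x=1\oplus s(1-p_x^1)\oplus\dots\oplus s(1-p_x^m),\qquad
v'_x=s(p_x^0)\oplus\dots\oplus s(p_x^{m-1})\oplus1.
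\]
Then $P_x=v_x(b_0\oplus E)v_x$ and $P_x'=v_x'(E\oplus p_{x,1})v_x'$.

Let $\tau$ be the permutation matrix with $\tau^*(E\oplus p)\tau=p\oplus E$ for all $p$, and set $b=b_0\oplus E$ and $u_x=v_xz_xv_x'\tau$. Each of the families $v$, $z$ and $v'$ has $(R,4\epsilon')$-variation, so $u$ has $(R,\epsilon)$-variation. Finally $u_x^*bu_x=p_{x,1}\oplus E$, so $f_x=(p_{x,1}-q_0)\oplus0$. The assertion about the $U_x$ now follows from part (3) of Proposition \ref{forms}.
\end{proof}

The Dirac maps that we need are the following standard consequence of Bott periodicity. No uniformity in $F$ is claimed or required. Completely positive maps are applied to matrices entrywise.

\begin{lemma}\label{dirac}
Let $b\in M_k(C(\Sigma_F))$ be a Bott projection, and let $q=b(\infty)$. There are unital completely positive maps $\varphi_j$ from $C(\Sigma_F)$ to matrix algebras such that, as $j\to\infty$:
\begin{enumerate}
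\item $\|\varphi_j(fg)-\varphi_j(f)\varphi_j(g)\|\to0$ for all $f,g\in C(\Sigma_F)$;
\item $\varphi_j(b)$ is within $o(1)$ of a projection of rank $\rank\varphi_j(q)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is an asymptotic morphism from $C_0(\R^2)$ to $\K$ that induces an isomorphism on $K_0$ \cite{ENN}. Take a tensor power of it, and compose with a reflection if necessary. This gives an asymptotic morphism $(\alpha_t)$ from $C_0(\C^F)$ to $\K$ that sends $[b]-[q]$ to the class of a rank one projection. By the Choi--Effros lifting theorem \cite{CE}, we may take each $\alpha_t$ to be completely positive and contractive. Its unital extension $\alpha_t^+$ to $C(\Sigma_F)$ is then completely positive.

Fix a dense sequence $(g_i)$ in $C_0(\C^F)$. Choose finite rank projections $e_j$ with $\|\alpha_j(g_i)-e_j\alpha_j(g_i)e_j\|\le1/j$ for $i\le j$, and let $\varphi_j$ be the compression of $\alpha_j^+$ to the range of $e_j$. Then $\alpha_j^+(f)=\varphi_j(f)\oplus f(\infty)(1-e_j)+o(1)$ for every $f$. Both assertions follow.
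\end{proof}

Combining the Bott and Dirac maps gives a statement about matrices, which is all we need for Theorem \ref{main}.

\begin{corollary}\label{matrices}
For all $R,\epsilon>0$ there is $S>0$ with the following property. For each non-empty finite $F\subseteq X$ there are finite dimensional Hilbert spaces $L$ and $L'$, projections $P\le P'$ on $L$ with $P'-P$ of rank one, unitaries $(W_x)_{x\in F}$ on $L$, and contractions $V,V_x:L\to L'$, such that:
\begin{enumerate}
\item $(W_x)$ has $(R,\epsilon)$-variation;
\item $\|W_x^*P'W_x-P-V^*V_x\|\le\epsilon$ for all $x\in F$;
\item $V_x^*V_y=0$ whenever $d(x,y)>S$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition \ref{bott} with $R$ and $\epsilon/2$. Let $\varphi=\varphi_j$ be as in Lemma \ref{dirac}, with $j$ large. Let $L$ be the space on which $\varphi(b)$ acts, and put $P=\varphi(q)$.

Up to errors that tend to zero with $j$, each $\varphi(u_x)$ is a unitary $W_x'$, and $\varphi(b)$ is a projection of rank $\rank P+1$. Write this projection as $W^*P'W$ with $W$ unitary and $P'\ge P$, and put $W_x=WW_x'$. As $\varphi$ is completely contractive, (1) holds for large $j$. Moreover,
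\[
W_x^*P'W_x=\varphi(u_x^*bu_x)+o(1)=P+\varphi(f_x)+o(1).
\]

Let $\varphi=V^*\rho(\cdot)V$ be a Stinespring dilation on $M_k(C(\Sigma_F))$. Put $V_x=\rho(f_x)V$, and let $L'$ be the span of the ranges of $V$ and the $V_x$. Each $f_x$ is a difference of projections, so $V_x$ is a contraction. Since $V^*V_x=\varphi(f_x)$ and $V_x^*V_y=\varphi(f_xf_y)$, we obtain (2) and (3).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainsec}

\subsection{Reduction to block diagonal operators}

We formulate the reduction so that it also applies in Section \ref{cbcsec}. Let $\Omega$ be a set, each of whose elements $\omega$ is assigned a non-empty finite set $\supp\omega\subseteq X$. The \emph{cells} of an operator $T$ on $\ell^2(\Omega,\H)$ are the sets $\supp\omega\cup\supp\omega'$ for which $T(\omega,\omega')\ne0$. The \emph{size} of $T$ is the supremum of the diameters of its cells. Each cell of a product $TT'$ lies in the union of a cell of $T$ and a cell of $T'$ that meet. For Roe algebras we take $\Omega=X$ and $\supp x=\{x\}$, so that size is propagation.

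Let $A_0$ be a $*$-algebra of operators of finite size that is closed under multiplication by characteristic functions of subsets of $\Omega$. Let $A$ be any $C^*$-completion of $A_0$. Given a family $\F$ of disjoint non-empty finite subsets of $X$, called \emph{blocks}, let $A_\F$ be the closure in $A$ of the set of $T\in A_0$ each of whose cells lies in a block.

\begin{lemma}\label{blocks}
Let $I$ be an ideal in $A$. If $K_*(I\cap A_\F)=0$ for every $\F$, then $K_*(I)=0$.
\end{lemma}

\begin{proof}
We use the following standard fact: if $B$ is the closure of an increasing union of $C^*$-subalgebras $B_m$ of $A$, then $I\cap B$ is the closure of the union of the $I\cap B_m$.

For $Y\subseteq X$, let $A(Y)$ be the closure of the set of $T\in A_0$ whose cells lie in $Y$. Call $Y$ \emph{sparse} if it is a disjoint union of finite sets $Y_n$ with $d(Y_n,Y\setminus Y_n)\to\infty$. In this case $A(Y)$ is the closure of the increasing union of the algebras $A_{\F_m}$, where the blocks of $\F_m$ are the non-empty sets among $Y_1\cup\dots\cup Y_m,\ Y_{m+1},\ Y_{m+2},\dots$. Hence $K_*(I\cap A(Y))=0$.

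Fix $o\in X$. For $i=0,1$, let $Z_i$ be the union of the annuli $\{x\mid n^2\le d(o,x)<(n+1)^2\}$ with $n\equiv i$ modulo $2$, and let $Z_{i,k}$ be its closed $k$-neighbourhood. The sets $Z_{i,k}$ and $Z_{0,k}\cap Z_{1,k}$ are sparse. The algebras $A^i=\overline{\bigcup_kA(Z_{i,k})}$ are ideals in $A$. Splitting the rows of $T\in A_0$ according to whether $\supp\omega$ meets $Z_0$ shows that $A^0+A^1=A$. Also,
\[
A^0\cap A^1=\overline{A^0A^1}=\overline{\textstyle\bigcup_kA(Z_{0,k}\cap Z_{1,k})}.
\]
So $I\cap A^0$, $I\cap A^1$ and their intersection all have zero $K$-theory. The first two ideals have sum $I$, and the Mayer--Vietoris sequence completes the proof.
\end{proof}

\subsection{$K$-theory of the kernel}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A=C^*_{max}(X)$, fix a family of blocks $\F$, and put $J=\ker\lambda\cap A_\F$. By Lemma \ref{blocks} and the six-term exact sequence, it suffices to show that $K_*(J)=0$. A class in $K_1(J)$ or in $K_0(J)\cong K_1(C_0(\R,J))$ is represented by a unitary $1+a$ with $a\in J\otimes B$, where $B$ is $M_m(\C)$ or $C_0(\R,M_m(\C))$. Note that $\|a\|\le2$.

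Define $A'$ and $J'$ in the same way as $A$ and $J$, with $\H\otimes\ell^2$ in place of $\H$. By Lemma \ref{fund}, the entrywise amplification $T\mapsto T\otimes1$ is a $*$-homomorphism from $\C[X]$ to the multiplier algebra of $A'$. By universality it extends to $A$. A bounded family $g=(g_x)_{x\in X}$ of operators on $\ell^2$ acts on $A'$ as the diagonal multiplier with entries $1\otimes g_x$, and this action preserves $J'$. We write $ag$ for $(a\otimes1)g$. If every $g_x$ has finite rank, then $ag\in J'\otimes B$. We need two further observations.

(a) \emph{There are $R>0$ and $0<\epsilon\le\frac1{10}$ such that $\|[a\otimes1,g]\|\le\frac1{10}$ for every family $g$ of contractions that has $(R,\epsilon)$-variation on each block.} Indeed, for a block diagonal $T\in\C[X]$, the commutator $[T\otimes1,g]$ has entries $T(x,y)\otimes(g_y-g_x)$. Approximate $a$ by a finite sum of elementary tensors involving such $T$, and apply Lemma \ref{fund}.

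(b) \emph{Let $g$ be a family of contractions, and let $S>0$. Suppose that $g_x^*g_y=0$ whenever $x$ and $y$ lie in the same block and $d(x,y)>S$. Then $ag=0$.} Indeed, for a block diagonal $T\in\C[X]$, the matrix $g^*(T\otimes1)g$ has entries $T(x,y)\otimes g_x^*g_y$. It thus has propagation at most $S$, whatever the propagation of $T$, and its entries have norm at most $\|\lambda(T)\|$. By Lemma \ref{fund} and continuity,
\[
\|g^*(c\otimes1)g\|\le2N_S\|\lambda(c)\|\quad\text{for all }c\in A_\F.
\]
Taking $c=c_0^*c_0$ shows that $(c_0\otimes1)g=0$ for every $c_0\in J$, and (b) follows.

Apply Corollary \ref{matrices} to each block, with $R$ and $\epsilon$ as in (a). The resulting $S$ is the same for all blocks. For each block, identify $L$ and $L'$ with subspaces of $\ell^2$ in such a way that $P'-P$ is one fixed rank one projection $e$. Extend each $W_x$ by the identity and the other operators by zero. At points outside all blocks, let $W_x=1$ and let the other operators vanish. We obtain diagonal multipliers $W$, $P$, $P'$, $V$ and $g=(V_x)$.

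The multipliers $P$, $P'$ and $V^*$ are constant on blocks, so they commute with $a\otimes1$. In particular, $1+aP$ and $1+aP'$ are unitaries. By (a) and part (2) of Corollary \ref{matrices}, the unitary $W^*(1+aP')W$ is within $\frac1{10}+2\epsilon<1$ of
\[
1+aP+aV^*g=1+aP+V^*(ag)=1+aP,
\]
where the last equality is (b). Conjugation by a unitary multiplier acts trivially on $K$-theory, so $[1+aP']=[1+aP]$ in $K_1(J'\otimes B)$. But $1+aP'=(1+aP)(1+ae)$, and therefore $[1+ae]=0$.

Finally, identify $J'$ with $J$ using a unitary $\H\otimes\ell^2\cong\H$. The map $c\mapsto c\otimes e$ then becomes conjugation by an isometric multiplier of $J$, which induces the identity on $K$-theory. Hence $[1+a]=0$.
\end{proof}

\section{Proof of Theorem \ref{cbc}}\label{cbcsec}

\subsection{The structure algebra}

For a proper metric space $P$, let $D^*(P)$ be the $C^*$-algebra generated by the finite propagation operators on an ample $P$-module that commute with $C_0(P)$ modulo compact operators. There is a natural long exact sequence
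\[
\cdots\to K_i(P)\to K_i(C^*(P))\to K_i(D^*(P))\to K_{i-1}(P)\to\cdots,
\]
in which the first displayed map between $K$-groups is assembly \cite[Chapter 12]{HR}. Consequently $K_*(D^*(P))=0$ if $P$ is a simplex. Also, $\mu$ is an isomorphism for $X$ if and only if $\lim_rK_*(D^*(P_r(X)))=0$, where the Rips complexes $P_r(X)$ carry the coarse structure of $X$.

Let $\Omega$ be the set of finitely supported probability measures on $X$ with rational values, and let $\supp\omega$ have its usual meaning. Let $D_0$ be the algebra of operators of finite size on $\ell^2(\Omega,\H)$ that commute modulo compact operators with each coordinate function $\omega\mapsto\omega(x)$. Let $D$ be its norm closure.

The space $\ell^2(\Omega\cap P_r(X),\H)$ is an ample $P_r(X)$-module, and the coordinate functions generate $C_0(P_r(X))$. So $D$ is the closure of the increasing union of the algebras $D^*(P_r(X))$, and we must show that $K_*(D)=0$. By Lemma \ref{blocks}, it suffices to show that $\D=D_\F$ has zero $K$-theory for each family of blocks $\F=(F_n)$.

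For a finite set $G\subseteq X$, let $D(G)$ consist of the elements of $D_0$ whose cells lie in $G$. This is $D^*$ of the simplex spanned by $G$, or zero if $G$ is empty. Thus
\begin{equation}\label{simplex}
K_*(D(G))=0.
\end{equation}
Each coordinate function involves at most one block. Hence $\D$ is the closure in $\prod_nD(F_n)$ of the set of bounded sequences of uniformly bounded size.

Write $\Sigma_n=\Sigma_{F_n}$ and $\K=\K(\ell^2)$. In the same way, define
\[
\D_\K\subseteq\prod_nD(F_n)\otimes\K\qquad\text{and}\qquad\D_\Sigma\subseteq\prod_nC(\Sigma_n,D(F_n)\otimes\K)
\]
as the closures of the sets of bounded sequences of uniformly bounded size. The size of a function on $\Sigma_n$ is the supremum of the sizes of its values.

\subsection{Vanishing of its $K$-theory}

\begin{proof}[Proof of Theorem \ref{cbc}]
Let $1+a$ be a unitary with $a\in\D\otimes B$, where $B$ is $M_m(\C)$ or $C_0(\R,M_m(\C))$. We show that $[1+a]=0$. Choose $R$ and a finite sum $a'$ of elementary tensors, involving only operators of size at most $R$, such that $\|a-a'\|\le\frac1{10}$.

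Choose a point $\kappa(\omega)\in\supp\omega$ for each $\omega$, and let $\chi_x$ be the characteristic function of $\kappa^{-1}(x)$. Suppose that for each $n$ we have a family $(g_x)_{x\in F_n}$ of matrix valued continuous functions on $\Sigma_n$, with a common norm bound. These define a multiplier $g=(\sum_{x\in F_n}\chi_x\otimes g_x)_n$ of $\D_\Sigma$. As before, we write $ag$ for $(a\otimes1)g$. If the families have $(R,\epsilon)$-variation and $T\in\D$ has size at most $R$, then the decomposition in Lemma \ref{fund} gives $\|[T\otimes1,g]\|\le2N_R\epsilon\|T\|$.

We can therefore apply Proposition \ref{bott} to every block, with $\epsilon$ so small that $\|[a'\otimes1,u]\|\le\frac1{10}$. Here the $u_x$ are extended to $\ell^2$ by the identity, and $b$, $q$ and the $f_x$ are extended by zero. The multipliers $b$ and $q$ commute with $a\otimes1$, and $u^*bu=q+f$.

\medskip
\emph{Step 1: $[1+ab]=[1+aq]$ in $K_1(\D_\Sigma\otimes B)$.}

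The unitary $u^*(1+ab)u(1+aq)^*$ is within $\frac3{10}$ of
\[
(1+aq+af)(1+aq)^*=1+af(1+a^*q).
\]
This in turn is within $\frac4{10}$ of $y=1+a'f(1+a'^*q)$. So $y$ is invertible, and $[y]=[1+ab]-[1+aq]$.

For $\xi\in\Sigma_n$, put
\[
G(\xi)=\{z\in F_n\mid d(z,x)\le R\text{ for some }x\in F_n\text{ with }\xi\in U_x\}.
\]
This set has diameter at most $S+2R$, and it contains all cells of $y(\xi)-1$. Define
\[
\T_n=\{T\in C(\Sigma_n,D(F_n)\otimes\K)\mid T(\xi)\in D(G(\xi))\otimes\K\text{ for all }\xi\},\qquad\T=\prod_n\T_n.
\]
Every element of $\T$ has size at most $S+2R$, so $\T\subseteq\D_\Sigma$. Also $y-1\in\T\otimes B$. It is thus enough to show that $K_*(\T)=0$. The algebras $\T_n$ are stable, and $K$-theory commutes with products of stable $C^*$-algebras \cite[Section 2.7]{WY}. So we need only show that $K_*(\T_n)=0$ for each $n$.

For $G\subseteq F_n$, the set $O_G=\{\xi\mid G(\xi)\supseteq G\}$ is open, and $\Lambda_G=\{\xi\mid G(\xi)=G\}$ is closed in $O_G$. Let $I_j$ be the ideal of functions in $\T_n$ that vanish wherever $|G(\xi)|<j$. Then $I_1=\T_n$, and $I_j=0$ for $j>|F_n|$. Restriction gives an isomorphism
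\[
I_j/I_{j+1}\cong\bigoplus_{|G|=j}C_0(\Lambda_G)\otimes D(G)\otimes\K.
\]
It is onto because each function in the summand indexed by $G$ extends to an element of $C_0(O_G,D(G)\otimes\K)\subseteq I_j$. By (\ref{simplex}) and the K\"unneth theorem, every summand has zero $K$-theory. Hence so does $\T_n$.

\medskip
\emph{Step 2: $[1+a\otimes e]=0$ in $K_1(\D_\K\otimes B)$, where $e\in\K$ is a rank one projection.}

After increasing $m$, Step 1 gives a path of unitaries $1+c_t$ from $1+ab$ to $1+aq$, with $c_t\in\D_\Sigma\otimes B$. For each $n$, the $n$th components of the $c_t$ form a compact set. The maps in Lemma \ref{dirac} remain asymptotically multiplicative after tensoring with an identity map, and uniformly so on compact sets. We may therefore choose one of them, say $\varphi^{(n)}$, for each $n$, so that $\Phi=(\varphi^{(n)}\otimes\mathrm{id})_n$ satisfies
\[
\|\Phi(c_t^*c_t)-\Phi(c_t)^*\Phi(c_t)\|\le\tfrac12,\qquad\|\Phi(c_tc_t^*)-\Phi(c_t)\Phi(c_t)^*\|\le\tfrac12
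\]
for all $t$. We also arrange that, on the $n$th block, $\varphi^{(n)}(b)$ is within $\frac1{10}$ of a projection $P_n'$ whose rank is one more than that of $P_n=\varphi^{(n)}(q)$.

The map $\Phi$ is completely contractive and does not increase size. After identifying each matrix algebra over $\K$ with $\K$, it therefore maps $\D_\Sigma\otimes B$ to $\D_\K\otimes B$. So $1+\Phi(c_t)$ is a path of invertible elements. It starts within $\frac15$ of the unitary $1+aP'$ and ends at $1+aP$, where $P'=(P_n')$ and $P=(P_n)$. Hence $[1+aP']=[1+aP]$.

Conjugating $P$ and $P'$ by unitary multipliers that are constant on blocks, we may assume that $P_n'=P_n+e$ with $P_ne=0$. Then $1+aP'=(1+aP)(1+a\otimes e)$, which proves the assertion.

\medskip
\emph{Step 3.} A unitary $\H\otimes\ell^2\cong\H$ induces a $*$-homomorphism $\D_\K\to\D$. Its composition with $c\mapsto c\otimes e$ is conjugation by an isometric multiplier of $\D$. Hence $[1+a]=0$, and $\mu$ is an isomorphism. Since $\mu=\lambda_*\circ\mu_{max}$, Theorem \ref{main} shows that $\mu_{max}$ is an isomorphism too.
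\end{proof}

\section{Spaces that contain an expander}\label{sharpsec}

We now drop the assumption that $X$ contains no expander. We use the following results of Willett and Yu \cite{WY1,WY2}. Let $Y$ be a coarse disjoint union of finite connected graphs of uniformly bounded degree, with girth tending to infinity. Then $\mu_{max}$ is an isomorphism for $Y$. If the graphs form an expander, then $\mu$ is not surjective.

Results close to the next lemma appear in \cite{Kun,BFK}, and subgraphs of large girth are used to separate the maximal and reduced norms in \cite{FLZ}. We include a proof of the version that we need.

\begin{lemma}\label{girth}
Suppose that $X$ contains an expander. There is $R'>0$ such that, for every $g\in\N$ and every finite $Z\subseteq X$, there is a finite set $V\subseteq X\setminus Z$ with $|V|\ge g$ for which $G_{R'}(V)$ has a spanning subgraph that is a $1$-expander of girth greater than $g$.
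\end{lemma}

\begin{proof}
Let $G_R(F)$ be an $h$-expander with Laplacian $\Delta$, where $n=|F|$ is large in terms of $g$ and $Z$. By Cheeger's inequality there is $k$, depending only on $h$ and $N_R$, such that the symmetric stochastic matrix $M=(1-\Delta/2N_R)^k$ has spectrum in $[0,10^{-3}]$ on the orthogonal complement of the constants. Put $R'=kR$. The entries of $M$ are at most $10^{-3}+1/n$, and they vanish when $d(x,y)>R'$.

Form a random graph on $F$ by including each edge $xy$ independently with probability $100M(x,y)$. Call $A\subseteq F$ \emph{balanced} if $n/5\le|A|\le4n/5$. For such $A$,
\[
\mathbb{E}|\partial A|=100\langle(1-M)\chi_A,\chi_A\rangle\ge99\,|A|\,|F\setminus A|/n\ge15n.
\]
By Chernoff's bound, with probability at least $1-2^ne^{-15n/8}$ every balanced set has $|\partial A|\ge7n$. The expected number of cycles of length $l$ is at most $100^l\operatorname{Tr}(M^l)\le100^l+10^{-l}n$. For large $n$, these bounds sum to at most $n/2$ over $3\le l\le g$.

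So there is an outcome in which every balanced set has $|\partial A|\ge7n$ and there are at most $n$ cycles of length at most $g$. Delete one edge from each such cycle. Delete also the edges that meet $Z$, of which there are at most $N_{R'}|Z|\le n$. The remaining graph has girth greater than $g$, and every balanced set has $|\partial A|\ge5n$.

Start with $V=F$. While some $A\subseteq V$ with $|A|\le|V|/2$ is joined to $V\setminus A$ by fewer than $|A|$ edges, remove $A$ from $V$. The set $U$ of removed vertices always satisfies $|\partial U|\le|U|\le n$, so it is never balanced. A single step cannot take $|U|$ from below $n/5$ to above $3n/5$. The process therefore stops with $|V|>4n/5$, and the graph induced on $V$ is a $1$-expander. It has no isolated vertices, so $V$ is disjoint from $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
If $Y$ contains an expander and has an injective bornologous map to $X$, then $X$ contains an expander. So (1) implies (2) and (3), by Theorems \ref{main} and \ref{cbc}.

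Suppose that (1) fails. Lemma \ref{girth} gives $1$-expanders of uniformly bounded degree on disjoint subsets of $X$, with size and girth tending to infinity, whose edges have length at most $R'$. Let $Y$ be the coarse disjoint union of these graphs with their path metrics. The inclusion $Y\to X$ is injective and bornologous. For $Y$, the map $\mu_{max}$ is an isomorphism and $\mu=\lambda_*\circ\mu_{max}$ is not surjective. Hence (2) and (3) both fail.
\end{proof}

\begin{proof}[Proof of Corollary \ref{box}]
One implication is Theorem \ref{main}. For the other, recall that $\mu_{max}$ is an isomorphism for these spaces \cite{CWY13}. Also, $\mu$ is an isomorphism only if the inclusion of the compact operators in the ideal $I_G\subseteq C^*(X)$ of ghost operators is an isomorphism on $K$-theory \cite[Proposition 35]{FS}.

Suppose that $X=\bigsqcup_nX_n$ contains an expander. A sufficiently large set $F$ with $G_R(F)$ connected lies in a single $X_n$. We can thus find $h$-expanders $G_R(F_i)$, with $|F_i|\to\infty$, in distinct components. Fix a unit vector $\zeta\in\H$, and let $p$ be the projection onto the closed span of the vectors $\chi_{F_i}\otimes\zeta$. The spectral gap shows that $p\in C^*(X)$. Its entries tend to zero, so $p\in I_G$.

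Compression to the components defines a $*$-homomorphism $C^*(X)\to\prod_n\K/\bigoplus_n\K$ that annihilates the compact operators. It sends $[p]$ to a non-zero element of $\prod_n\Z/\bigoplus_n\Z$. So $[p]\in K_0(I_G)$ does not come from the compact operators. Hence $\mu$ is not an isomorphism, and neither is $\lambda_*$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} \emph{G.~Arzhantseva and R.~Tessera}, Relative expanders, Geom. Funct. Anal. \textbf{25} (2015), 317--341.

\bibitem{ABS} \emph{M.~F. Atiyah, R.~Bott, and A.~Shapiro}, Clifford modules, Topology \textbf{3}, suppl.~1 (1964), 3--38.

\bibitem{BFK} \emph{I.~Benjamini, M.~Fraczyk, and G.~Kun}, Expander spanning subgraphs with large girth, arXiv:2012.15502.

\bibitem{BST} \emph{I.~Benjamini, O.~Schramm, and \'A.~Tim\'ar}, On the separation profile of infinite graphs, Groups Geom. Dyn. \textbf{6} (2012), 639--658.

\bibitem{BGL} \emph{B.~M. Braga, C.~Gartland, G.~Lancien, P.~Motakis, E.~Perneck\'a, and Th.~Schlumprecht}, Expanders prevent Property (H), arXiv:2609.22416.

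\bibitem{CWY13} \emph{X.~Chen, Q.~Wang, and G.~Yu}, The maximal coarse Baum--Connes conjecture for spaces which admit a fibred coarse embedding into Hilbert space, Adv. Math. \textbf{249} (2013), 88--130.

\bibitem{CWY15} \emph{X.~Chen, Q.~Wang, and G.~Yu}, The coarse Novikov conjecture and Banach spaces with Property (H), J. Funct. Anal. \textbf{268} (2015), 2754--2786.

\bibitem{CE} \emph{M.-D. Choi and E.~G. Effros}, The completely positive lifting problem for $C^*$-algebras, Ann. of Math. \textbf{104} (1976), 585--609.

\bibitem{DT} \emph{J.~Deng and G.~Tian}, Property A and the identification of the maximal and reduced uniform Roe algebras, arXiv:2611.20074.

\bibitem{DWY} \emph{J.~Deng, Q.~Wang, and G.~Yu}, The coarse Baum--Connes conjecture for certain relative expanders, Adv. Math. \textbf{424} (2023).

\bibitem{ENN} \emph{G.~A. Elliott, T.~Natsume, and R.~Nest}, The Heisenberg group and $K$-theory, $K$-Theory \textbf{7} (1993), 409--428.

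\bibitem{FS} \emph{M.~Finn-Sell}, Fibred coarse embeddings, a-T-menability and the coarse analogue of the Novikov conjecture, J. Funct. Anal. \textbf{267} (2014), 3758--3782.

\bibitem{FLZ} \emph{B.~Fu, K.~Li, and J.~Zhang}, Quasi-locality and weak containment for Roe algebras, arXiv:2611.21255.

\bibitem{GWY} \emph{G.~Gong, Q.~Wang, and G.~Yu}, Geometrization of the strong Novikov conjecture for residually finite groups, J. reine angew. Math. \textbf{621} (2008), 159--189.

\bibitem{GLW} \emph{L.~Guo, K.~Li, and Q.~Wang}, $K$-theory of ghostly ideals for $\ell^p$-coarsely embeddable spaces, arXiv:2511.22438.

\bibitem{GLWZ} \emph{L.~Guo, Z.~Luo, Q.~Wang, and Y.~Zhang}, $K$-theory of the maximal and reduced Roe algebras of metric spaces with A-by-CE coarse fibrations, arXiv:2110.15624.

\bibitem{HK} \emph{N.~Higson and G.~Kasparov}, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, Invent. Math. \textbf{144} (2001), 23--74.

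\bibitem{HLS} \emph{N.~Higson, V.~Lafforgue, and G.~Skandalis}, Counterexamples to the Baum--Connes conjecture, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem{HR} \emph{N.~Higson and J.~Roe}, Analytic $K$-Homology, Oxford University Press (2000).

\bibitem{Hul} \emph{A.~Hulanicki}, Means and F\o lner conditions on locally compact groups, Studia Math. \textbf{27} (1966), 87--104.

\bibitem{Hume} \emph{D.~Hume}, A continuum of expanders, Fund. Math. \textbf{238} (2017), 143--152.

\bibitem{KY} \emph{G.~Kasparov and G.~Yu}, The Novikov conjecture and geometry of Banach spaces, Geom. Topol. \textbf{16} (2012), 1859--1880.

\bibitem{Kun} \emph{G.~Kun}, Expanders have a spanning Lipschitz subgraph with large girth, arXiv:1303.4982.

\bibitem{Mat} \emph{J.~Matou\v{s}ek}, On embedding expanders into $\ell_p$ spaces, Israel J. Math. \textbf{102} (1997), 189--197.

\bibitem{OAI} \emph{OpenAI}, A counterexample to the coarse Novikov conjecture, preprint (2026), \texttt{github.com/openai/math}.

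\bibitem{Roe} \emph{J.~Roe}, Index Theory, Coarse Geometry, and Topology of Manifolds, CBMS Regional Conference Series in Mathematics \textbf{90}, American Mathematical Society (1996).

\bibitem{SW} \emph{J.~\v{S}pakula and R.~Willett}, Maximal and reduced Roe algebras of coarsely embeddable spaces, J. reine angew. Math. \textbf{678} (2013), 35--68; arXiv:1110.1531.

\bibitem{Tes} \emph{R.~Tessera}, Coarse embeddings into a Hilbert space, Haagerup property and Poincar\'e inequalities, J. Topol. Anal. \textbf{1} (2009), 87--100.

\bibitem{WXYZ} \emph{J.~Wang, Z.~Xie, G.~Yu, and B.~Zhu}, $\ell^p$-coarse Baum--Connes conjecture for $\ell^q$-coarse embeddable spaces, arXiv:2411.15070.

\bibitem{WY1} \emph{R.~Willett and G.~Yu}, Higher index theory for certain expanders and Gromov monster groups, I, Adv. Math. \textbf{229} (2012), 1380--1416.

\bibitem{WY2} \emph{R.~Willett and G.~Yu}, Higher index theory for certain expanders and Gromov monster groups, II, Adv. Math. \textbf{229} (2012), 1762--1803.

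\bibitem{WY} \emph{R.~Willett and G.~Yu}, Higher Index Theory, Cambridge University Press (2020).

\bibitem{Yu} \emph{G.~Yu}, The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space, Invent. Math. \textbf{139} (2000), 201--240.

\end{thebibliography}

\end{document}
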